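# The Arnold–Givental inequality for pairs of real Lagrangians, and a counterexample to Oh's volume conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_1,L_2$ be any two real forms of a compact Kähler manifold. We prove that $\#(L_1\cap\phi(L_2))\ge\dim H_*(L_1\cap L_2;\mathbb F_2)$ for every Hamiltonian diffeomorphism $\phi$ that makes the intersection transverse. The same holds on any closed symplectic manifold for two anti-symplectic involutions that preserve a common metric. The proof is a geometric reduction to a single involution, where the Tate–Floer complex of Bai, Shelukhin, Wang and Xu is available. By an independent elementary argument, we also disprove Oh's conjecture that Einstein real forms of positive Ricci curvature minimize volume under Hamiltonian deformations.

## 1. Introduction

Write $b(Y)=\dim H_*(Y;\mathbb F_2)$. We use the convention $\iota_{X_H}\omega=-dH$ and write $\phi_H^t$ for the flow of $H$. Submanifolds may have components of different dimensions. A *real form* of a Kähler manifold is a connected component of the fixed set of an anti-holomorphic isometric involution.

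### Previous results

The Arnold–Givental conjecture concerns the fixed set $L$ of one anti-symplectic involution. It asserts that $\#(L\cap\phi(L))\ge b(L)$ whenever $\phi$ is Hamiltonian and the intersection is transverse. Partial results are due to Givental [G], Oh [O2], Lazzarini, Fukaya–Oh–Ohta–Ono and Frauenfelder [F]. Bai, Shelukhin, Wang and Xu [BSWX] proved the conjecture in August 2026, and Hirschi and Porcelli have also announced a proof.

Much less is known for two different involutions. Iriyeh, Sakai and Tasaki [IST] treated monotone Hermitian symmetric spaces of compact type, under an assumption on minimal Maslov numbers. They computed the Floer homology of two real forms and deduced a *generalized Arnold–Givental inequality* in the irreducible case. Motivated by this problem, Ikawa, Iriyeh, Okuda, Sakai and Tasaki [IIOST] determined the discrete intersections of two real flag manifolds defined by commuting involutions. Baba, Ikawa and Ohno [BIO] removed the commutativity assumption. These last two papers move the real forms only by isometries.

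### New results

**Theorem A.** *Let $(M,\omega)$ be a closed symplectic manifold, and let $\tau_1,\tau_2$ be anti-symplectic involutions that preserve a common Riemannian metric. Let $L_i$ be a union of connected components of $\operatorname{Fix}\tau_i$. If $\phi$ is a Hamiltonian diffeomorphism and $\phi(L_2)$ is transverse to $L_1$, then*
$$\#\bigl(L_1\cap\phi(L_2)\bigr)\ \ge\ b(L_1\cap L_2).$$

The hypothesis holds whenever $\tau_2\tau_1$ has finite order. It also holds for any two real forms of any compact Kähler manifold. In particular, if two real forms are transverse, no Hamiltonian isotopy leads to a transverse intersection with fewer points. There is no assumption of monotonicity, homogeneity or commutativity, and none on Maslov numbers.

The case $\tau_1=\tau_2$, $L_i=\operatorname{Fix}\tau_i$ is the Arnold–Givental conjecture. The metric hypothesis cannot be dropped, since one could conjugate $\tau_1$ by a Hamiltonian diffeomorphism that creates many intersection points.

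For flag manifolds, Theorem A gives the exact answer.

**Corollary 1.1.** *Let $G$ be a compact connected simple Lie group with two involutions $\vartheta_1,\vartheta_2$, and let $\mathfrak p_i\subset\mathfrak g$ be their $(-1)$-eigenspaces. Let $\mathfrak a\subset\mathfrak p_1\cap\mathfrak p_2$ be maximal abelian, with restricted root system $\tilde\Sigma$. For $0\ne x_0\in\mathfrak a$, give $M=\operatorname{Ad}(G)x_0$ the Kirillov–Kostant–Souriau form and put $L_i=M\cap\mathfrak p_i$. Then*
$$\min\{\#(L_1\cap\phi(L_2)) : \phi\in\operatorname{Ham}(M),\ L_1\pitchfork\phi(L_2)\}=\#\bigl(W(\tilde\Sigma)x_0\bigr).$$

*Proof.* The set $L_i$ is the fixed set of the anti-holomorphic isometry $-\vartheta_i$. By [BIO, Theorems 2.5, 4.1 and 4.2], some $a\in G$ makes $L_1\cap\operatorname{Ad}(a)L_2$ discrete, of cardinality $\#(W(\tilde\Sigma)x_0)$. This intersection is transverse because both submanifolds are totally geodesic. Apply Theorem A to this pair. ∎

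For the triality examples in [BIO, §5], the minima are therefore $12$, $6$ and $6$.

**Corollary 1.2.** *Let $f$ be a symplectomorphism of a closed symplectic manifold that preserves a Riemannian metric, for example one of finite order. If $\phi$ is Hamiltonian and $\phi f$ has only nondegenerate fixed points, then $\#\operatorname{Fix}(\phi f)\ge b(\operatorname{Fix}f)$.*

*Proof.* On $(M\times M,\omega\oplus-\omega)$ use $\tau_1(x,y)=(y,x)$, $\tau_2(x,y)=(f^{-1}y,fx)$ and $\mathrm{id}\times\phi$. ∎

A principal use of such inequalities in [IOS, IST] is the following conjecture from [O1], which we state as in [IOS].

> **Oh's conjecture.** Let $L$ be the fixed set of an anti-holomorphic isometric involution of a Kähler–Einstein manifold. If $L$ is a compact Einstein manifold of positive Ricci curvature, then $\operatorname{vol}\phi(L)\ge\operatorname{vol}L$ for every Hamiltonian diffeomorphism $\phi$.

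The conclusion is known for $\mathbb RP^n\subset\mathbb CP^n$ (Kleiner–Oh [O1]), for the sphere in the complex quadric $Q_n$ [IST], and for the flat torus in $Q_2$ [IOS].

View $Q_n$ as the space of oriented planes in $\mathbb R^{p+1}\oplus\mathbb R^{q+1}$, where $p+q=n$. Consider the real form
$$L_{p,q}=\{x\wedge y: x\in S^p,\ y\in S^q\}\cong (S^p\times S^q)/\pm1 .$$

**Theorem B.** *If $p,q\ge1$, $a,b\geq 0$ and $a+b=p-1$, then*
$$\inf_{\phi\in\operatorname{Ham}(Q_n)}\operatorname{vol}\phi(L_{p,q})\ \le\ \operatorname{vol}L_{a,n-a}+\operatorname{vol}L_{b,n-b}.$$
*Consequently, Oh's conjecture is false for $L_{k,k}\subset Q_{2k}$ for every $k\ge4$.*

### Method

The Lagrangians $L_1$ and $L_2$ need not even be diffeomorphic. Nevertheless, both appear in the real locus of a *single* involution on the symplectic mapping torus of $\tau_2\tau_1$. Half a turn of the mapping torus moves $L_2$ into the fibre containing $L_1$.

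We compactify the mapping torus so that the rotation becomes a Hamiltonian circle action on a closed manifold (§3). We then insert $\phi$ into a long neck and compare with the Arnold–Givental bound (§4). The caps contribute extra clean intersections, which cancel exactly against their contribution to the homology of the real locus. Section 5 treats infinite order and individual components.

The one deep input is the complex constructed in the preprint [BSWX]. Because of the clean intersections, we need the complex itself and not only the final inequality. Theorem 2.1 lists exactly what we use. Theorem B does not depend on it.

## 2. A Morse–Bott Arnold–Givental inequality

Let $(X,\omega)$ be closed, let $\sigma$ be an anti-symplectic involution, and put $R=\operatorname{Fix}\sigma$. Fix a compatible almost complex structure $J$ with $\sigma_*J=-J$, and use the associated metric.

A one-periodic Hamiltonian $H$ is *symmetric* if $H_{-t}=H_t\circ\sigma$. Then $x^\dagger(t)=\sigma x(-t)$ defines an involution on its one-periodic orbits. As Lu [Lu] observed, $x\mapsto x(0)$ identifies the orbits satisfying $x=x^\dagger$ with
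$$I(H)=R\cap(\phi_H^{1/2})^{-1}(R).$$
Nondegenerate symmetric Hamiltonians are $C^2$-dense among symmetric ones. Indeed, one first makes $I(H)$ transverse and then applies the regularization in [BSWX, §§1.1, 2.2].

Let $\Lambda$ be the universal Novikov field in a variable $q$ over $\mathbb F_2((z))$. Let $\overline{\mathcal M}_E(x,y)$ be the space of stable Floer trajectories of energy $E$ from $x$ to $y$, modulo translation. These may be broken and may carry sphere bubbles.

**Theorem 2.1 (the Tate–Floer complex of [BSWX]).** *Let $H$ be symmetric and nondegenerate. The $\Lambda$-vector space $V$ spanned by the contractible one-periodic orbits carries a differential*
$$dx=\sum_y\sum_{E\ge0}\sum_{k\ge0}n_{E,k}(x,y)\,q^Ez^k\,y,\qquad n_{E,k}(x,y)\in\mathbb F_2,$$
*with the following properties.*

1. *$\dim_\Lambda H(V,d)\ge b(R)$.*
2. *$n_{E,k}(x,y)=0$ if $\overline{\mathcal M}_E(x,y)$ and $\overline{\mathcal M}_E(x,y^\dagger)$ are empty.*
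3. *The part of $d$ with $E=0$ is $x\mapsto z(x+x^\dagger)$.*
4. *If $E>0$ and $\overline{\mathcal M}_E(x,y)$ consists of finitely many regular unbroken cylinders without bubbles, then $n_{E,0}(x,y)$ is their number mod 2.*

Here generators are rescaled by their actions. Property 1 is the main result of [BSWX], obtained from an equivariant PSS map.

The other properties are read off from the definition of the coefficients. These count Floer trajectories paired with gradient lines on an infinite-dimensional sphere, using the Fukaya–Ono–Parker perturbations of [BX]. Empty moduli spaces contribute zero. At energy zero only the gradient lines remain, which gives property 3. For $k=0$ the gradient line is constant. In the situation of property 4 the moduli space is then regular, with no boundary and no isotropy. In that case the perturbation is an ordinary small transverse perturbation and does not change the count.

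**Proposition 2.2.** *Let $H$ be symmetric, and let $C\subset R$ be a closed submanifold. Suppose that:*

- *near $C$ the function $H$ is independent of $t$;*
- *$C$ is a Morse–Bott critical manifold of $H$ in $X$, and $\operatorname{Hess}H$ has operator norm less than $1$ along $C$;*
- *$I(H)$ consists of $C$ and $N$ further points, all of them transverse intersections.*

*Then $N+b(C)\ge b(R)$.*

The local analysis below follows Salamon–Zehnder [SZ] and Poźniak [P].

*Proof.* **Step 1: perturbation.** Along $C$, the fixed space of $d\phi_H^1=\exp(J\operatorname{Hess}H)$ is exactly $TC$. So $C$ has an invariant neighbourhood $U$ such that every one-periodic orbit meeting $\overline U$ is a constant orbit in $C$.

Take an invariant cutoff function $\kappa$, supported in $U$ and equal to $1$ near $C$. Replace $H$ by $\kappa H+(1-\kappa)H'$, where $H'$ is symmetric, nondegenerate and sufficiently $C^2$-close to $H$. Every new orbit is close to an old one. It therefore either lies in $C$, or misses $\overline U$ and is nondegenerate. By transversality, exactly $N$ orbits of the second kind are symmetric.

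Choose a self-indexing Morse function $f$ on $C$ that is Morse–Smale for the induced metric. Extend it to a $\sigma$-invariant function supported in a small tubular neighbourhood, and constant on the normal fibres near $C$. Then $\nabla f$ is tangent to $C$ along $C$.

For small $\varepsilon>0$, the Hamiltonian $H_\varepsilon=H+\varepsilon f$ is symmetric and nondegenerate. Its orbits are the critical points of $f|_C$ and the orbits of the second kind.

**Step 2: trajectories of small energy.** We claim that, for small $\varepsilon$, every stable Floer trajectory of $H_\varepsilon$ with energy in $(0,2\varepsilon)$ is a gradient line of $\varepsilon f$ in $C$ between critical points of adjacent index, and is regular. Below, $o(1)$ refers to $\varepsilon\to0$ and is uniform in the trajectory.

The energy is too small for sphere bubbles. Let $u$ be a cylinder of positive energy in the trajectory. The mean value inequality gives $\sup|\partial_su|=o(1)$. Hence each loop $u(s,\cdot)$ is $C^1$-close to a one-periodic orbit of $H$.

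It follows that $u$ stays near one nondegenerate orbit or near one component of $C$. In the first case both ends are that orbit and the energy is zero. So the second case holds, and $|du|=o(1)$.

Trivialize $u^*TX$ using a Hermitian connection, first along $u(\cdot,0)$ and then along the short geodesics from $u(s,0)$ to $u(s,t)$. The linearized operator becomes
$$D=\partial_s+i\partial_t+S(s,t),\qquad |S|\le1+o(1).$$
The data are independent of $t$ near $C$, so $w=\partial_tu\in W^{1,2}$ satisfies $Dw=0$. In $L^2$ norms,
$$\|\partial_tw\|\le\|(\partial_s+i\partial_t)w\|\le(1+o(1))\|w\|.$$

Each loop $u(s,\cdot)$ is closed and short, so $|\int w\,dt|\le o(1)\int|w|\,dt$. Wirtinger's inequality then gives $\|\partial_tw\|\ge(2\pi-o(1))\|w\|$. Thus $w=0$, and $u$ is a gradient line of $H_\varepsilon$.

Let $\ell$ be the distance to $C$. Near $C$ we have $|\nabla H|^2\ge c\ell^2$ for some $c>0$. Also $\langle\nabla H,\nabla f\rangle=O(\ell^2)$, because $\nabla f\in\ker\operatorname{Hess}H$ along $C$. So $H$ is monotone along $u$, and strictly monotone off $C$. It has the same limit at both ends, so $u$ lies in $C$.

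The energy of $u$ is therefore $\varepsilon$ times the difference of Morse indices. Since the total energy is less than $2\varepsilon$, this difference is $1$ and the trajectory is unbroken.

It remains to prove regularity. The operator $D$ now preserves the splitting into $t$-independent sections and sections of mean zero in $t$.

- On sections of mean zero, $\partial_s+i\partial_t$ has an inverse of $L^2$ norm at most $1/2\pi$. So $D$ is invertible there.
- On $t$-independent sections, $D$ is the linearized gradient flow operator. It preserves sections of $u^*TC$, and is surjective on them by the Morse–Smale condition.
- The induced operator on the normal bundle is $\nabla_s+S^\perp(s)$. Here $S^\perp$ is symmetric and uniformly invertible, and $|\nabla_sS^\perp|=O(\varepsilon)$. Integration by parts shows that this operator and its adjoint are bounded below, so it is invertible.

This proves the claim.

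**Step 3: ranks.** By Step 2 and properties 2–4,
$$d=z(1+\dagger)+q^\varepsilon\bigl(\partial+O(z)\bigr)+O(q^{2\varepsilon}).$$
The middle term involves only the critical points of $f|_C$, and $\partial$ is the Morse differential of $f|_C$ or its transpose.

Let $m$ be the number of pairs $\{x,x^\dagger\}$ of generators with $x\ne x^\dagger$. In the matrix of $d$, divide the columns indexed by critical points by $q^\varepsilon$, and then set $q=0$. This cannot increase the rank. The result is block diagonal. One block is $z(1+\dagger)$, of rank $m$, and the other is $\partial+O(z)$.

Hence $\operatorname{rk}d\ge m+\operatorname{rk}\partial$. Since $\dim V\le N+\#\operatorname{Crit}(f|_C)+2m$, property 1 gives
$$b(R)\le\dim V-2\operatorname{rk}d\le N+\#\operatorname{Crit}(f|_C)-2\operatorname{rk}\partial=N+b(C).\qquad∎$$

## 3. Closing up the mapping torus

In §§3–4 we assume that $L_i=\operatorname{Fix}\tau_i$ and that $g=\tau_2\tau_1$ satisfies $g^n=1$. We may assume that $M$ is connected and that $F=L_1\cap L_2$ is nonempty. Write $M^g=\operatorname{Fix}g$, so that $F=M^g\cap L_1$.

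Define
$$W=(M\times\mathbb R^2)\big/\bigl((x,\theta,r)\sim(gx,\theta+1,r)\bigr),$$
with symplectic form $\omega+dr\wedge d\theta$. The function $\mu=r$ generates the action $\rho_t(x,\theta,r)=(x,\theta+t,r)$ of the circle $\mathbb T=\mathbb R/n\mathbb Z$.

Since $\tau_1g\tau_1=g^{-1}$, the formula $\sigma(x,\theta,r)=(\tau_1x,-\theta,r)$ defines an anti-symplectic involution preserving $\mu$. Since $g\tau_1=\tau_2$ and $gL_1=\tau_2L_1$, we have
$$\begin{aligned}\operatorname{Fix}\sigma&=(L_1\times\{0\}\times\mathbb R)\ \sqcup\ (L_2\times\{\tfrac12\}\times\mathbb R),\\ \rho_{-1/2}(\operatorname{Fix}\sigma)&=(L_2\times\{0\}\times\mathbb R)\ \sqcup\ (\tau_2L_1\times\{\tfrac12\}\times\mathbb R).\end{aligned}\tag{1}$$

**Lemma 3.1.** *For every $B>0$ there is a closed symplectic manifold $X$ with a Hamiltonian $\mathbb T$-action $\rho$, a moment map $\mu$, and an anti-symplectic involution $\sigma$ preserving $\mu$, such that:*

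*(a) the region $\{|\mu|<B\}$, with all these structures, is $\{|r|<B\}\subset W$;*

*(b) $\operatorname{Fix}\rho_1=Y_0\sqcup Y_1$, where $Y_0=M^g\times S^2\subset\{|\mu|\le B\}$ is obtained from $M^g\times(\mathbb R/\mathbb Z)\times[-B,B]$ by collapsing the boundary circles, and $Y_1\subset\{|\mu|>B\}$ is fixed pointwise by $\mathbb T$.*

The proof is a real version of the resolution of cyclic singularities by Niederkrüger and Pasquotto [NP], based on Lerman's symplectic cut [Le].

*Proof.* In this proof we multiply $\mu$ by $n$, so that the circle is $\mathbb R/\mathbb Z$.

**The inductive step.** Suppose that $\mu$ is proper and has no critical points over an interval around $c$. Let $m$ be the largest order of a stabilizer on $\mu^{-1}(c)$. Over a smaller interval, all stabilizers have order at most $m$. Let $Z$ be the fixed set of $\mathbb Z_m$ over that interval. It is a symplectic submanifold, invariant under $\rho$ and $\sigma$, and all its points have stabilizer exactly $\mathbb Z_m$.

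Choose a compatible complex structure on its normal bundle $\nu$ that is preserved by $\rho$ and reversed by $\sigma$. Decompose $\nu=\bigoplus_{j=1}^{m-1}\nu_j$, where $\rho_{1/m}$ acts on $\nu_j$ by $e^{2\pi ij/m}$. The involution $\sigma$ is antilinear and reverses the circle, so it preserves each $\nu_j$.

Choose invariant unitary connections on the $\nu_j$. The equivariant Moser argument identifies a neighbourhood of $Z\cap\mu^{-1}(c)$ with an open subset of $\nu$ carrying the form
$$\omega_Z+\tfrac12\,d\bigl(\omega(v,\nabla v)\bigr).$$
The identification respects $\sigma$ as well as $\rho$, since all forms in Moser's equation change sign under $\sigma$.

On this neighbourhood put $Q(v)=\pi\sum_jj|v_j|^2$. This function is invariant under $\rho$ and $\sigma$. It generates the circle action $\lambda_t(v)=\sum_je^{2\pi ijt}v_j$, and $\lambda_{1/m}=\rho_{1/m}$. Thus $(\mu-Q)/m$ generates a circle action
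$$\eta_t=\rho_{t/m}\lambda_{-t/m}$$
of period $1$. It is free because it is free on the base $Z$.

Now restrict the whole manifold to $\{\mu<c+\varepsilon\}$. There the set $\{\mu-Q\ge c\}$ is contained in $\{c\le\mu<c+\varepsilon,\ Q<\varepsilon\}$. For small $\varepsilon$ it therefore stays away from the edge of our neighbourhood.

Remove $\{\mu-Q>c\}$ and collapse the $\eta$-orbits in $\{\mu-Q=c\}$. Locally the result is the smooth symplectic quotient
$$\bigl\{(v,w)\in\nu\times\mathbb C:\ (\mu-Q)(v)/m+\pi|w|^2=c/m\bigr\}\big/S^1 .$$
The function $\mu$ and its circle action descend, and $\mu$ is still proper over values below $c+\varepsilon$. The map $(v,w)\mapsto(\sigma v,\bar w)$ descends to an anti-symplectic involution.

The region $\{\mu<c\}$ is unchanged. On the level $c$, the only change is that the orbits in $Z$ collapse to fixed points.

We claim that every stabilizer above the level $c$ now has order less than $m$. Off the collapsed hypersurface this holds because $Z\cap\{\mu>c\}$ has been removed. On the collapsed hypersurface, $\rho_t$ acts as $\lambda_t$, and a point $[v]$ above the level $c$ has $Q(v)>0$. If $\lambda_tv=\eta_sv$, projecting to $Z$ gives $s=0$. So the stabilizer is contained in $\mathbb Z_j$ for any $j$ with $v_j\ne0$. This proves the claim. In particular, if $m=1$, nothing remains above the level $c$.

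**Iteration.** Apply the step to $W$ at the level $r=B$. Here $m=n$ and $Z$ is the part of $W$ coming from $M^g$, so the step closes the upper end of $Y_0$. Apply it again at a slightly higher level, and continue. The integer $m$ decreases each time, so after finitely many steps the upper end is compact. Treat the lower end in the same way, using $-\mu$.

Every point beyond the two initial levels is either fixed by the circle or has a stabilizer of order less than $n$. This gives (b). ∎

Put $R=\operatorname{Fix}\sigma\subset X$ and $C=R\cap Y_1$. On $Y_0$ the involution is the product of $\tau_1$ and a reflection of $S^2$. Hence
$$R\cap Y_0=F\times S^1,\qquad R\cap X^{\mathbb T}=F\sqcup F\sqcup C.$$
The circle $S^1$ consists of the meridians $\theta=0$ and $\theta=\frac12$, joined at the poles.

**Lemma 3.2.** $b(R)\ge2b(F)+b(C)$.

*Proof.* This is one half of a theorem of Duistermaat [D], and it has a short proof. Let $R_k=R\cap X^{\mathbb Z_{2^k}}$. A generator of $\mathbb Z_{2^{k+1}}$ acts as an involution on $X^{\mathbb Z_{2^k}}$, so it commutes with $\sigma$ there. It therefore acts on $R_k$, with fixed set $R_{k+1}$. Smith's inequality gives $b(R_k)\ge b(R_{k+1})$. For large $k$ we have $R_k=R\cap X^{\mathbb T}$. ∎

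## 4. Theorem A for finite order and full fixed sets

Let $N=\#(L_1\cap\phi(L_2))$. The map $\phi'=\tau_2\phi^{-1}\tau_2$ is Hamiltonian, and
$$L_2\cap\phi'(\tau_2L_1)=\tau_2\phi^{-1}\bigl(\phi(L_2)\cap L_1\bigr)\tag{2}$$
also consists of $N$ transverse points.

Let $K_t$ and $K_t'$, for $t\in[0,1]$, generate $\phi$ and $\phi'$. For $A$ large enough, there is a cutoff function $\beta$, equal to $1$ on $[-1,1]$ and supported in $(-A+1,A-1)$, with
$$\|\beta'\|_\infty\max(\|K\|_\infty,\|K'\|_\infty)\le\tfrac1{20}.\tag{3}$$

Take $X$ from Lemma 3.1 with $B=A+2$. Choose a compatible $J$ that is preserved by $\rho$ and reversed by $\sigma$. We will construct a Hamiltonian satisfying the hypotheses of Proposition 2.2, with $2N$ transverse points in addition to $C$.

**Step 1: half a turn.** Choose $h:\mathbb R\to\mathbb R$ with $0<h'\le1$, with $h'=1$ near $[-B,B]$, and with $h'=\delta$ near $\mu(Y_1)$. Here $\delta>0$ is so small that $\delta|\operatorname{Hess}\mu|<1$ along $C$. Put
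$$R'=(\phi_{h(\mu)}^{1/2})^{-1}(R).$$

Let $x\in R$ and $t=h'(\mu(x))$. Since $\sigma\rho_{t/2}x=\rho_{-t/2}x$, we have $x\in R'$ exactly when $\rho_tx=x$. Every nonconstant $\rho$-orbit has minimal period at least $1$, with equality only in $Y_0$. Therefore
$$R\cap R'=(F\times S^1)\sqcup C.$$
Near this set both $R$ and $R'$ are totally geodesic, so the intersection is clean.

**Step 2: moving the intersection into the neck.** Choose a function $G$ on $X$ such that:

- $G=r^2/2$ on $\{|\theta|\le\frac15,\ |r|\le A+1\}$;
- $G=(A+1)^2+1-r^2/2$ on $\{|\theta-\frac12|\le\frac15,\ |r|\le A+1\}$;
- $G|_{F\times S^1}$ is pulled back from a function on $S^1$ whose only critical points are the two points with $r=0$;
- $G$ vanishes near $C$.

The third condition is compatible with the first two, because $G$ can increase monotonically along each of the two arcs through the poles.

Put $R'_\varepsilon=\phi_G^\varepsilon(R')$. Suppose that points $x_k=\phi_G^{\varepsilon_k}(y_k)\in R$, with $y_k\in R'$ and $\varepsilon_k\downarrow0$, converge to $x\in F\times S^1$. Work in a chart in which $R$ and $R'$ are both linear. The quotients $(x_k-y_k)/\varepsilon_k$ show that $X_G(x)\in T_xR+T_xR'$. This space is $\omega$-orthogonal to $T_x(F\times S^1)$. So $x$ is critical for $G|_{F\times S^1}$, and $r(x)=0$.

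Consequently, for small $\varepsilon>0$, the intersection $R\cap R'_\varepsilon$ outside the neck $\{|r|\le A\}$ is exactly $C$. Fix such an $\varepsilon$ with $\varepsilon A<\frac1{10}$. By (1), the part of $R'_\varepsilon$ inside the neck consists of the two sheets
$$L_2\times\{\theta=\varepsilon r\}\qquad\text{and}\qquad\tau_2L_1\times\{\theta=\tfrac12-\varepsilon r\}.$$

**Step 3: inserting $\phi$.** Choose a smooth odd function $c$ on $[-A,A]$ such that:

- $c'(0)>0$, and $0<c\le\frac1{10}$ on $(0,A]$;
- $c=\frac1{10}$ on $[1,A-1]$;
- $c(r)=\varepsilon r$ near $\pm A$.

The odd function $c(r)-\varepsilon r$ has a primitive $k(r)$ with compact support in $(-A,A)$. Let $\chi(\theta)$ equal $1$ for $|\theta|\le\frac15$ and have support in $|\theta|<\frac14$. The time-one map of $\chi(\theta)k(r)$ takes the first sheet to $L_2\times\{\theta=c(r)\}$.

Next apply the time-one map of $\chi(\theta)\beta(r)K_t(x)$. Where $\chi=1$, its equations are
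$$\dot r=0,\qquad\dot\theta=\beta'(r)K_t(x),\qquad\dot x=\beta(r)X_{K_t}(x).$$
The coordinate $\theta$ changes only where $1\le|r|\le A-1$. There it starts at $\pm\frac1{10}$, and by (3) it moves by at most $\frac1{20}$. So the resulting sheet meets $R$ only at $r=0$.

For $|r|<1$ this sheet is $\phi(L_2)\times\{\theta=c(r)\}$. It therefore meets $R$ transversely in exactly $N$ points.

Do the same to the second sheet, in the disjoint region $|\theta-\frac12|<\frac14$, using $-c$ and $K'$. By (2), this gives $N$ further transverse points.

Let $\Xi$ be the composite of the Hamiltonian diffeomorphisms in Steps 2 and 3. We have shown that $R\cap\Xi(R')$ consists of $C$ and $2N$ further transverse points.

**Step 4: the symmetric Hamiltonian.** Join the identity to $\Xi$ by a Hamiltonian isotopy $\Xi_t$, $t\in[0,\frac12]$. We may take it to be stationary near both ends and generated by a function vanishing near $C$.

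The isotopy $\phi^t_{h(\mu)}\Xi_t^{-1}$ is generated by a Hamiltonian $H_t$ that equals $h(\mu)$ near $C$. It also equals $h(\mu)$ everywhere for $t$ near $0$ and $\frac12$. So $H_{-t}=H_t\circ\sigma$ extends it to a smooth symmetric Hamiltonian, and
$$I(H)=R\cap\Xi(R').$$

At $x\in C$, the Hessian $\delta\operatorname{Hess}\mu$ preserves the splitting $T_xR\oplus(T_xR)^\perp$. Its kernel in $T_xR$ is $T_xC$. Its eigenvalues are determined by the weights of the action, so they form a finite set as $x$ varies.

Add to $H$ a small positive multiple of a $\sigma$-invariant function that equals $\operatorname{dist}(\cdot,R)^2$ near $C$. The Hessian becomes invertible on $(T_xR)^\perp$, and its norm remains less than $1$. Thus $C$ becomes a Morse–Bott critical manifold in $X$.

The points of $C$ remain in $I(H)$. Since the intersection was clean along $C$, no new intersection points appear near $C$. The $2N$ transverse points persist, and there are no others.

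Proposition 2.2 and Lemma 3.2 now give
$$2N+b(C)\ \ge\ b(R)\ \ge\ 2b(F)+b(C).$$
Hence $N\ge b(F)$. ∎

## 5. The general case of Theorem A

### 5.1. Reduction to finite order

Let $\Gamma$ be the closure of the group generated by $g=\tau_2\tau_1$ in the isometry group of $M$. It is a compact abelian Lie group acting symplectically. Each $\tau_i$ acts on it by inversion.

The action has finitely many isotropy groups, and $g$ lies in no proper closed subgroup. So $M^{g'}=M^\Gamma$ for all $g'\in\Gamma$ close to $g$.

Elements of finite order are dense in $\Gamma$. Choose $a\in\Gamma$ close to the identity so that $g'=a^2g$ has finite order. Put $\tau_2'=a\tau_2a^{-1}$ and $L_2'=aL_2$. Then $\tau_2'\tau_1=g'$.

Both $L_1\cap L_2$ and $L_1\cap L_2'$ lie in $M^\Gamma$, which $a$ fixes pointwise. So these two sets are equal. By transversality, $\#(L_1\cap\phi(L_2'))=\#(L_1\cap\phi(L_2))$ when $a$ is close enough to the identity.

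We may therefore assume $g^n=1$.

### 5.2. Selecting components

**Lemma 5.1.** *Let $(M,\tau_i,L_i,\phi)$ be as in Theorem A, with $g^n=1$. There are data $(\hat M,\hat\tau_i,\hat L_i,\hat\phi)$ of the same kind, with $\hat\tau_2\hat\tau_1$ of finite order, such that:*

- *$\hat L_1=\operatorname{Fix}\hat\tau_1$;*
- *$\hat L_2=\operatorname{Fix}\hat\tau_2$ if $L_2=\operatorname{Fix}\tau_2$;*
- *$b(\hat L_1\cap\hat L_2)=2b(L_1\cap L_2)$ and $\#(\hat L_1\cap\hat\phi(\hat L_2))=2\,\#(L_1\cap\phi(L_2))$.*

Apply the lemma twice, exchanging the indices and inverting the Hamiltonian diffeomorphism in between. This reduces Theorem A to the case proved in §4.

*Proof.* **A bundle with real points only over $L_1$.** Take an embedding $\iota:M\to\mathbb R^l$. Take a $\tau_1$-invariant function equal to $1$ on $L_1$ and to $-1$ on the rest of $\operatorname{Fix}\tau_1$. Pair this function with $\iota-\iota\circ\tau_1$ and normalize. We obtain
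$$v=(v_0,\dots,v_l):M\to S^l,\qquad v\circ\tau_1=(v_0,-v_1,\dots,-v_l).$$

Let $\gamma_0,\dots,\gamma_l$ be pairwise anticommuting real symmetric matrices, of size at least $4$, with $\gamma_j^2=1$. Let $E_x$ be the $(+1)$-eigenspace of $\sum_jv_j(x)\gamma_j$; this is the usual Clifford model of the Bott bundle. Then $\gamma_0E_x=E_{\tau_1x}$.

Put $\mathcal E=E\oplus\mathbb Re$, with $e$ a unit vector, and let $T=\gamma_0\oplus(-1)$. This is an isometric involution covering $\tau_1$. Over $L_1$ the bundle is constant, and $T$ is the reflection in $e^\perp$. Over the rest of $\operatorname{Fix}\tau_1$ we have $T=-1$.

Let $\pi:Y\to M$ be the bundle of oriented planes in $\mathcal E$. Define an involution $s$ of $Y$ by applying $T$ and reversing the orientation. Its fixed points are exactly the planes over $L_1$ that contain $e$. Thus
$$\operatorname{Fix}s=L_1\times S,$$
where $S$ is a sphere.

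Choose a $T$-invariant metric connection on $\mathcal E$. The form $d\langle\nabla e_1,e_2\rangle$ on the bundle of orthonormal pairs descends to the standard coupling form $\Omega$ on $Y$. It is closed and symplectic on the fibres. Horizontal and vertical vectors are $\Omega$-orthogonal, and $s^*\Omega=-\Omega$.

**Lifting both involutions.** Define
$$\hat M=\{(y_k)_{k\in\mathbb Z/2n}\in Y^{2n}:\ \pi(y_k)=g^k\pi(y_0)\}.$$
It fibres over $M$ by $\hat\pi(y)=\pi(y_0)$. For small $\varepsilon>0$, the form
$$\omega_\varepsilon=\hat\pi^*\omega+\varepsilon\sum_k\operatorname{pr}_k^*\Omega$$
is symplectic. The formulas
$$(\hat\tau_1y)_k=s\,y_{-k},\qquad(\hat\tau_2y)_k=s\,y_{-k-1}$$
define anti-symplectic involutions covering $\tau_1$ and $\tau_2$. Their product is the cyclic shift.

Put $\hat L_1=\operatorname{Fix}\hat\tau_1$ and $\hat L_2=\operatorname{Fix}\hat\tau_2\cap\hat\pi^{-1}(L_2)$. These are fibre bundles over $L_1$ and $L_2$ respectively. A point of their intersection has all $y_k$ equal and fixed by $s$. So
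$$\hat L_1\cap\hat L_2=(L_1\cap L_2)\times S,$$
which doubles the total Betti number.

**Lifting $\phi$.** Let $K_t$ generate $\phi$. The form $\omega_\varepsilon$ is block diagonal for the horizontal and vertical splitting. As $\varepsilon\to0$, the flow of $K_t\circ\hat\pi$ therefore converges smoothly to the horizontal lift of the flow of $K_t$. Call the limiting time-one map $\Phi$. It acts on each coordinate $y_k$ by a linear isometry.

Consider $\hat L_1\cap\Phi(\hat L_2)$ in the fibre over a point $x\in L_1\cap\phi(L_2)$. Order the indices as
$$0,\,-1,\,1,\,-2,\,2,\,\dots,\,n-1,\,-n .$$
The equations of $\Phi(\hat L_2)$ and of $\hat L_1$ alternately identify consecutive coordinates, through linear isometries and reversals of orientation. The only remaining conditions are $e\in y_0$ and $e\in y_{-n}$.

So the intersection in this fibre is the set of oriented planes $y_0\subset\mathcal E_x$ containing both $e$ and a certain unit vector $e'$. If $e'\ne\pm e$, there are exactly two such planes. They are transverse solutions, since an element of $\operatorname{Hom}(y_0,y_0^\perp)$ that kills $e$ and $e'$ is zero.

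We can arrange $e'\ne\pm e$ by following $\Phi$ with a rotation of the coordinate $y_0$ in each of these finitely many fibres. Extend the Hamiltonians of these rotations to a function $P$ on $\hat M$. As $\varepsilon\to0$, the flow of $\varepsilon P$ converges smoothly to the fibrewise Hamiltonian flow of $P$.

For the limit of $\hat\phi=\phi^1_{\varepsilon P}\phi^1_{K\circ\hat\pi}$, the intersection is then transverse in both base and fibre. It has two points over each point of $L_1\cap\phi(L_2)$. Transversality gives the same total count for small $\varepsilon>0$. ∎

This completes the proof of Theorem A.

## 6. Proof of Theorem B

Represent a point of $Q_n$ by an orthonormal pair $(e,f)$. The standard Kähler–Einstein metric is $|de^\perp|^2+|df^\perp|^2$, where $\perp$ denotes projection to the orthogonal complement of the plane. The Kähler form pulls back to a constant multiple of $d\langle de,f\rangle$.

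The submanifold $L_{p,q}$ is the whole fixed set of the anti-holomorphic isometric involution that applies $\operatorname{diag}(1_{p+1},-1_{q+1})$ and reverses orientation. It is locally isometric to $S^p\times S^q$. Writing $v_j=\operatorname{vol}S^j$, we have
$$\operatorname{vol}L_{p,q}=\tfrac12v_pv_q.$$
For $k\ge2$, the manifold $L_{k,k}$ is Einstein with positive Ricci curvature.

**A Hamiltonian deformation.** Let $\psi$ be an even smooth function on $S^p$ with $|\nabla\psi|<1$. For $t\in[0,1]$ and $(x,y)\in S^p\times S^q$, put
$$e=x,\qquad f=t\nabla\psi(x)+\sqrt{1-t^2|\nabla\psi(x)|^2}\;y .$$
The plane $e\wedge f$ is unchanged by $(x,y)\mapsto(-x,-y)$. It meets $\mathbb R^{p+1}$ exactly in the line $\mathbb Rx$, so it determines $\pm(x,y)$ smoothly. We obtain an isotopy of embeddings of $L_{p,q}$, starting at the inclusion.

On $[0,1]\times S^p\times S^q$ we have $d\langle de,f\rangle=dt\wedge d\psi$. So this is an exact Lagrangian isotopy, and it extends to a Hamiltonian isotopy of $Q_n$.

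**Its volume.** Write $x=(\cos s\,\xi,\ \sin s\,\eta)$, with $\xi\in S^a$, $\eta\in S^b$ and $0\le s\le\pi/2$. Let $\beta(s)\in[0,\pi/2)$ be smooth and vanish near both endpoints. Take $\psi=\psi(s)$ with $\psi'=\sin\beta$.

At $t=1$ we have $f=\sin\beta\,\partial_sx+\cos\beta\,y$. With the unit normal vector $\nu=\cos\beta\,\partial_sx-\sin\beta\,y$, we compute
$$\begin{aligned}de^\perp&=\cos\beta\,ds\;\nu+\cos s\,d\xi+\sin s\,d\eta,\\ df^\perp&=d\beta\;\nu-\sin\beta\sin s\,d\xi+\sin\beta\cos s\,d\eta+\cos\beta\,dy .\end{aligned}$$
The induced metric is therefore
$$(\cos^2\beta\,ds^2+d\beta^2)+P_1^2|d\xi|^2+P_2^2|d\eta|^2+\cos^2\beta\,|dy|^2,$$
where $P_1^2=1-\cos^2\beta\sin^2s$ and $P_2^2=1-\cos^2\beta\cos^2s$. The volume is
$$\tfrac12v_av_bv_q\int_0^{\pi/2}P_1^aP_2^b\cos^q\beta\,\sqrt{\cos^2\beta+\beta'^2}\;ds.\tag{4}$$

Let $\beta$ rise monotonically from $0$ to $\frac\pi2-\delta$ on $[\delta,2\delta]$, then stay constant, and then fall monotonically to $0$ on $[\frac\pi2-2\delta,\frac\pi2-\delta]$. Bound the square root in (4) by $\cos\beta+|\beta'|$. The first term contributes $O(\delta)$.

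On the rising interval, $P_1\to1$ and $P_2-\sin\beta\to0$ uniformly as $\delta\to0$. The contribution of $|\beta'|$ there tends to
$$\tfrac12v_av_bv_q\int_0^{\pi/2}\sin^b\beta\cos^q\beta\,d\beta=\tfrac12v_av_{b+q+1}=\operatorname{vol}L_{a,n-a}.$$
In the same way, the contribution of the falling interval tends to $\operatorname{vol}L_{b,n-b}$. This proves the inequality in Theorem B.

**The counterexamples.** Put $V_j=\operatorname{vol}L_{j,2k-j}$. For $k=4$, take $(a,b)=(1,2)$. Then
$$V_1+V_2=\Bigl(\frac\pi3+\frac{32}{15}\Bigr)\pi^4<3.19\,\pi^4<\frac{32}9\pi^4=V_4 .$$

For $k\ge5$, take $b=\lfloor k/2\rfloor$ and $a=k-1-b\le b$. Then $b+2<k$ and $2k\ge3b+3$. By strict log-convexity of the Gamma function, $V_j$ is strictly increasing for $0\le j\le k$. Using $v_{j+2}=2\pi v_j/(j+1)$, we get
$$V_k>V_{b+2}=\frac{2k-b-1}{b+1}\,V_b\ge2V_b\ge V_a+V_b .$$
So for every $k\ge4$, some Hamiltonian image of $L_{k,k}$ has strictly smaller volume than $L_{k,k}$. ∎
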